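\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bB}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\codim}{\operatorname{codim}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\title{On Hodge numbers of varieties with large Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $L$ be an ample divisor on a smooth complex projective $n$-fold $X$ with $L-K_X$ nef. We first show that $h^{k,0}(X)$, for $k<n$, is negligible compared with $L^n$ once the Seshadri constant of $L$ at a very general point is large. This proves Koll\'ar's inequality $\chi(X,K_X)\geq 0$ for varieties with generically large algebraic fundamental group. We then show that, if the algebraic fundamental group is large, the Betti numbers outside the middle degree grow sublinearly along a cofinal tower of covers. In particular, the conjectures of Hopf and Singer hold for aspherical projective manifolds with residually finite fundamental group.
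\end{abstract}
\maketitle

\section{Introduction}

A large fundamental group is expected to push the cohomology of a projective variety into the middle degree. A smooth complex projective variety $X$ has \emph{large fundamental group} if, for every irreducible curve in $X$, the fundamental group of its normalization has infinite image in $\pi_1(X)$. One says \emph{generically large} if this is required only of curves through a very general point. Replacing $\pi_1(X)$ by its profinite completion gives the notion of a (generically) large \emph{algebraic} fundamental group (see \cite[Chapter 4]{Kol}). Two well-known conjectures make the expectation precise.

\begin{conj}[{Koll\'ar \cite[18.12.1]{Kol}}]\label{conjK}
If $X$ has generically large fundamental group, then $\chi(X,K_X)\geq0$.
\end{conj}

\begin{conj}[{Hopf, Singer; see \cite[Chapter 11]{Luck02}}]\label{conjS}
If $X$ is a closed aspherical manifold of real dimension $2n$, then its $L^2$-Betti numbers vanish outside degree $n$, and $(-1)^n\chi_{\rm top}(X)\geq0$.
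\end{conj}

Green and Lazarsfeld \cite{GL} proved $\chi(X,K_X)\geq0$ for varieties of maximal Albanese dimension. Gromov \cite{Gro} proved the $L^2$-vanishing for K\"ahler hyperbolic manifolds, and his method was extended by Jost--Zuo \cite{JZ} and Cao--Xavier \cite{CX}. The results closest to ours are those of Deng and Wang \cite{DW1,DW2}, which follow work of Arapura and Wang \cite{AW}. They establish the two inequalities for projective manifolds when largeness is detected by a linear representation of $\pi_1(X)$.

In this paper we use neither representations nor special metrics. Di Cerbo and Di Cerbo \cite{DD} observed that a large algebraic fundamental group forces Seshadri constants to become large on finite \'etale covers. Write $\eps(L)$ for the Seshadri constant of $L$ at a very general point. One is led to a question that does not mention the fundamental group.

\begin{question}\label{Q}
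Let $L$ be ample with $L-K_X$ nef, and let $k<n=\dim X$. Does $h^{k,0}(X)/L^n$ tend to $0$ as $\eps(L)$ tends to infinity?
\end{question}

Our tool is the following criterion. Call $L$ \emph{admissible} if $L$ is very ample, $L-2K_X$ is nef, and $\wedge^kT_X\otimes L$ is globally generated for $1\leq k\leq n$. Let $p,q\colon X\times X\to X$ be the projections and $\Delta$ the diagonal. Fix an integer $b=b(n)>2$ with $(1+\frac3{b-2})^n<1+2^{-n}$. For positive integers $\ell,a,N$, put
$$\mathcal S_\ell(a,N)=H^0\big(X\times X,\ \mathcal O(\ell a\,p^*L+\ell\,q^*L)\otimes\mathcal I_\Delta^{\ell N}\big).$$
Let $\bB_N\subset X\times X$ be the common zero locus of all the spaces $\mathcal S_\ell(bN,N)$, $\ell\geq1$.

\begin{thm}\label{criterion}
For $n\geq2$ there are constants $C_0,C$, depending only on $n$, with the following property. Let $L$ be an admissible divisor on a smooth projective $n$-fold $X$, and let $N$ be a positive integer with $\eps(L)\geq C_0N$. Let $V\subset H^{r,s}(X)$ be a space of $L$-primitive classes of degree $k=r+s$, where $1\leq k<n$. Suppose that each irreducible component $R\neq\Delta$ of $\bB_N$ satisfies one of the following conditions:
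\begin{enumerate}
\item $\dim R<n$;
\item $u|_{q(R)}=0$ for all $u\in V$;
\item $p(R)\neq X$ and $(uL^{n-k})|_{p(R)}=0$ for all $u\in V$.
\end{enumerate}
Then $\dim V\leq CN^{k-n}L^n$.
\end{thm}

The proof applies the Hodge--Riemann relations to a K\"unneth component of the diagonal. Its model is the proof of the Castelnuovo--Severi inequality by the Hodge index theorem \cite{Groth}; see also Serre's K\"ahler analogue \cite{Serre}. To control $\bB_N$ we differentiate in the direction of the parameter, a technique of Ein, K\"uchle and Lazarsfeld \cite{EKL}.

The first application answers Question~\ref{Q}.

\begin{thm}\label{thmH}
For each $n$ there is a constant $C$ such that, for every smooth projective $n$-fold $X$ and every ample divisor $L$ with $L-K_X$ nef,
$$h^{k,0}(X)\leq C\,\eps(L)^{-\frac1{2n}}L^n\qquad(0\leq k<n).$$
In particular, this applies to $L=K_X$ when $K_X$ is ample.
\end{thm}

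By a \emph{tower} over $X$ we mean the connected \'etale covers $X_i\to X$ given by a decreasing sequence of normal subgroups $\Gamma_i\subset\pi_1(X)$ of finite index $g_i$. It is \emph{cofinal} if every subgroup of finite index contains some $\Gamma_i$. Cofinal towers exist because $\pi_1(X)$ is finitely generated.

\begin{thm}\label{thmK}
Let $X$ be a smooth projective $n$-fold with generically large algebraic fundamental group. Then $h^{k,0}(X_i)/g_i\to0$ for $k<n$ along any cofinal tower. Consequently $\chi(X,K_X)\geq0$.
\end{thm}

\begin{thm}\label{thmB}
Let $X$ be a smooth projective $n$-fold with large algebraic fundamental group. Then $b_j(X_i)/g_i\to0$ for $j\neq n$ along any cofinal tower. Consequently
$$(-1)^n\chi_{\rm top}(X)\geq0\quad\text{and}\quad(-1)^{n-r}\chi(X,\Omega_X^r)\geq0\quad(0\leq r\leq n).$$
\end{thm}

\begin{cor}\label{corS}
Conjecture~\ref{conjS} holds for aspherical complex projective manifolds with residually finite fundamental group.
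\end{cor}

Finitely generated linear groups are residually finite, so these inequalities include the linear cases recalled above. Since we work with finite covers, we do not settle the conjectures when largeness is invisible to the finite quotients of $\pi_1(X)$.

Section~\ref{s2} gathers the facts we need, together with an estimate for Hodge norms on a fibration. Theorem~\ref{criterion} is proved in Section~\ref{s3}. We deduce Theorems~\ref{thmH} and~\ref{thmK} in Section~\ref{s4}, and Theorem~\ref{thmB} in Section~\ref{s5}. The examples in Section~\ref{s6} explain the hypotheses.

\section{Preliminaries}\label{s2}

We work over $\bC$, and cohomology has complex coefficients. The letter $C$ denotes a positive constant which depends only on dimensions and may change from line to line.

\subsection{Seshadri constants and admissible divisors}\

For $L$ ample, $\eps(L;x)$ is the largest $t$ such that $L-tE_x$ is nef on the blow-up at $x$. It attains its maximum $\eps(L)$ at very general points, and $L^n\geq\eps(L)^n$. We use two standard results.
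\begin{enumerate}
\item[(S1)] If $\eps(L;x)>n+j$, then $|K_X+L|$ separates $j$-jets at $x$ (\cite[Theorem 5.1.17]{Laz}).
\item[(S2)] If $L^m\cdot Z\geq(m\alpha)^m$ for all subvarieties $Z$ of dimension $m\geq1$ not contained in a given countable union of proper closed subsets, then $\eps(L)\geq\alpha$ (\cite[Theorem 3.1]{EKL}).
\end{enumerate}

\begin{lem}\label{adm}
There is an integer $c=c(n)\geq n+2$ such that $cL_0$ is admissible whenever $L_0$ is ample and $L_0-K_X$ is nef.
\end{lem}
\begin{proof}
By the Angehrn--Siu theorem (\cite[Theorem 10.4.2]{Laz}), $c_1L_0$ is base point free for $c_1=\binom{n+1}2+2$. Hence $K_X+(n+2)c_1L_0+D$ is very ample for every nef $D$ (\cite[Example 1.8.23]{Laz}). So $c_2L_0$ and $c_2L_0-K_X$ are very ample for $c_2=(n+2)c_1+2$. Since $\Omega^1_X(2c_2L_0)$ is globally generated and $\wedge^kT_X=\Omega_X^{n-k}(-K_X)$, we may take $c=2nc_2$.
\end{proof}

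\subsection{Restriction of cohomology classes}\

Let $\Sigma$ be a closed subset of a smooth projective variety $X$. By Deligne \cite[8.2.7]{Del}:
\begin{enumerate}
\item[(D)] A class in $H^j(X)$ vanishes on $\Sigma$ if and only if it vanishes on a resolution of each irreducible component of $\Sigma$. In particular, such classes form a Hodge substructure.
\end{enumerate}

\begin{lem}\label{lef}
Let $L$ be very ample and let $B$ be the intersection of $e$ general members of $|L|$. If $u\in H^k(X)$, $k>\dim\Sigma-e$ and $(uL^e)|_\Sigma=0$, then $u|_{\Sigma\cap B}=0$.
\end{lem}
\begin{proof}
Let $e=1$. Then $B$ is transverse to a Whitney stratification of $\Sigma$, so $\Sigma\cap B$ has a tubular neighbourhood in $\Sigma$ (\cite[Part I, 1.11]{GM}). This gives an exact sequence
$$H^{k+1}(\Sigma\setminus B)\to H^k(\Sigma\cap B)\to H^{k+2}(\Sigma),$$
in which $u|_{\Sigma\cap B}$ maps to $(uL)|_\Sigma$. The first group is zero, since $\Sigma\setminus B$ is affine of dimension at most $k$. For $e>1$, apply this case to $uL^{e-1}$ and use induction.
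\end{proof}

\subsection{Hodge norms}\

On a compact K\"ahler $m$-fold $(Z,\omega)$, let $\|u\|$ be the $L^2$-norm of the harmonic representative of a class $u$. It is at most the norm of any other representative, and Poincar\'e duality is an isometry for these norms. If a real $(1,1)$-form $\gamma$ has eigenvalues $\lambda_i$ with respect to $\omega$, then $\tr\gamma=\sum\lambda_i$, $|\gamma|^2=\sum\lambda_i^2$, and
\begin{equation}\label{index}
\frac{\gamma\,\omega^{m-1}}{(m-1)!}=\tr\gamma\,\frac{\omega^m}{m!},\qquad
\frac{\gamma^2\omega^{m-2}}{(m-2)!}=\big((\tr\gamma)^2-|\gamma|^2\big)\frac{\omega^m}{m!}.
\end{equation}
If $\gamma$ is harmonic and $Z$ is connected, then $\tr\gamma$ is constant.

\begin{lem}\label{HR}
If $u\in H^{k,k}(Z)$ and $2k\leq m$, then
$$\|u\|^2\leq C\Big(\Big|\int_Zu\bar u\,\omega^{m-2k}\Big|+\|u\,\omega^{m-2k+1}\|^2\Big).$$
\end{lem}
\begin{proof}
Write the harmonic representative as $u_0+u_1$, with $u_0$ primitive and $u_1$ divisible by $\omega$. Multiplication by $\omega^{m-2k+1}$ preserves harmonic forms, kills $u_0$, and is pointwise injective on $2k$-forms divisible by $\omega$. So $\|u_1\|\leq C\|u\,\omega^{m-2k+1}\|$. The Hodge--Riemann relations give
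$$\|u_0\|^2\leq C\Big|\int u_0\bar u_0\,\omega^{m-2k}\Big|\leq C\Big|\int u\bar u\,\omega^{m-2k}\Big|+C\|u_1\|^2.\qedhere$$
\end{proof}

In part (2) of the next lemma, it is essential that the exponent is $k-1$ rather than $k$.

\begin{lem}\label{fib}
Let $f\colon Z\to B$ be a surjective morphism of smooth projective varieties with connected general fiber $F$, where $1\leq k=\dim B<n=\dim F$. Let $T$ be an ample $\bQ$-divisor on $Z$, and let $A$ be the pullback of an ample divisor of self-intersection $v$ on $B$. Fix $t\geq1$, a K\"ahler form $\omega$ in $T$, and the pullback $\beta\in A$ of a K\"ahler form on $B$. Let $\|\cdot\|$ be the norm defined by $\omega_t=\omega+t\beta$, and let $G$ be a $\bQ$-divisor on $Z$.
\begin{enumerate}
\item We have
$$\|FGT^{n-k}\|^2\leq\frac C{t^kv}\Big(|G^2T^{n-2}F|+\frac{(GT^{n-1}F)^2}{T^nF}\Big).$$
\item Suppose that $|G^iA^jT^{n+k-i-j}|\leq S$ for $i=1,2$ and $0\leq j\leq k$, and that $tS\leq A^kT^n$. Then $\|GT^{n-1}\|^2\leq Ct^{k-1}S$.
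\end{enumerate}
\end{lem}
\begin{proof}
Put $m=n+k$ and $dV=\omega_t^m/m!$. Write $\frac{\omega^n}{n!}\frac{(t\beta)^k}{k!}=\rho\,dV$, so that $0\leq\rho\leq1$.

(1) Denote the expression in parentheses by $Q$. By \eqref{index}, on a smooth fiber $F_x$ the harmonic representative of $G|_{F_x}$ has squared norm at most $CQ$. So any closed $(2k-2)$-form $\phi$ on $Z$ satisfies
$$\Big|\int_Z\phi\,FGT^{n-k}\Big|^2\leq CQ\int_{F_x}|\phi|^2\omega^n.$$
Integrate over $x\in B$ against $(t\beta)^k$, and use $\rho\leq1$ and Poincar\'e duality.

(2) Let $\gamma$ be the $\omega_t$-harmonic representative of $G$. At a point where $f$ is a submersion, split the tangent space orthogonally into a vertical and a horizontal part. Let $\gamma_0$ and $\omega_0$ be the purely vertical components of $\gamma$ and $\omega$, and put
$$\mathcal D=|\gamma|^2-\rho|\gamma_0|^2+\rho(\tr\gamma_0)^2.$$
Applying \eqref{index} on $Z$ and on the fibers, we get
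$$\int_Z\mathcal D\,dV=\int_Z(\tr\gamma)^2dV-\frac{G^2(T+tA)^{m-2}}{(m-2)!}+\frac{t^kG^2A^kT^{n-2}}{k!\,(n-2)!}.$$
In the last two terms the coefficients of $t^k$ cancel, and what remains is at most $Ct^{k-1}S$. Since $\tr\gamma$ is constant, the first term is at most
$$C\,\frac{(G(T+tA)^{m-1})^2}{(T+tA)^m}\leq C\,\frac{(t^kS)^2}{t^kA^kT^n}\leq Ct^{k-1}S.$$

It remains to check that $|\gamma\,\omega^{n-1}|^2\leq C\mathcal D$. The nonzero eigenvalues of $t\beta$ lie in $(0,1]$ and have product $\rho$. So the eigenvalues of $\omega-\omega_0$ lie in $[0,1-\rho]$. Comparing $\gamma\,\omega^{n-1}$ with $\gamma_0\,\omega_0^{n-1}=\frac1n(\tr\gamma_0)\,\omega_0^n$ gives
$$|\gamma\,\omega^{n-1}|^2\leq C\big((\tr\gamma_0)^2+|\gamma-\gamma_0|^2+(1-\rho)|\gamma|^2\big).$$
Each of $|\gamma-\gamma_0|^2$, $(1-\rho)|\gamma|^2$ and $\rho(\tr\gamma_0)^2$ is at most $\mathcal D$. Finally, $(1-\rho)(\tr\gamma_0)^2\leq n(1-\rho)|\gamma|^2\leq n\mathcal D$.
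\end{proof}

\subsection{Towers}\label{towers}\

We call a tower \emph{large at $x\in X$} if, for every irreducible curve $\Gamma$ through $x$, the degree over $\Gamma$ of the irreducible components of its preimage in $X_i$ tends to infinity. In this case $g_i\to\infty$. A cofinal tower is large at a very general point under the hypothesis of Theorem~\ref{thmK}, and at every point under that of Theorem~\ref{thmB}.

Given a tower, we fix a very ample $L_0$ on $X$ with $L_0-K_X$ nef and put $L=cL_0$. By Lemma~\ref{adm}, each pullback $L_i$ of $L$ to $X_i$ is admissible. By Kodaira vanishing, the direct image of $\mathcal O(L_i)$ on $X$ is $0$-regular with respect to $L_0$, hence globally generated. So each fiber of $X_i\to X$ imposes $g_i$ independent conditions on $|L_i|$.

The next lemma is essentially due to \cite{DD}.

\begin{lem}\label{grow}
If a tower is large at some point $x$, then $\eps(L_i)\to\infty$.
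\end{lem}
\begin{proof}
Otherwise we may assume that $\eps(L_i)<\alpha$ for all $i$, with $\alpha\geq1$. Put $e=(n\alpha)^n$. The union of the curves of degree at most $e$ in $X_i$ is closed, and it contains every positive-dimensional subvariety of degree at most $e$. By (S2) it is all of $X_i$.

Consider the effective $1$-cycles of degree at most $e$ on $X_i$ which meet the fiber over $x$. Their push-forwards form a nonempty compact subset of the Chow variety of $X$. These subsets decrease with $i$, so they have a common member. Some component of this cycle passes through $x$ and is dominated by a curve of degree at most $e$ in $X_i$ for infinitely many $i$. This contradicts largeness at $x$.
\end{proof}

\section{The diagonal criterion}\label{s3}

In this section $L$ is admissible, $n\geq2$, $d=L^n$ and $\eps=\eps(L)$. Put $P(t)=h^0(X,tL)$, so that $P(t)\leq t^nd+n$. Since $T_X\otimes L$ is globally generated, $\Omega^1_X$ is a subsheaf of $\mathcal O(L)^{\oplus n}$. Filtering by the powers of $\mathcal I_\Delta$, we obtain
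\begin{equation}\label{codim}
\codim\mathcal S_\ell(a,N)\leq\binom{\ell N+n-1}nP\big(\ell(a+N+1)\big),
\end{equation}
where the codimension is taken in $H^0(\ell aL)\otimes H^0(\ell L)$.

\begin{prop}\label{base}
Assume that $\eps\geq4nN$. Let $\Sigma\subset X$ be the union of the sets $q(R)$, where $R\neq\Delta$ runs over the irreducible components of $\bB_N$ with $p(R)=X$. Then:
\begin{enumerate}
\item $\Sigma\neq X$; in particular, $\Delta$ is a component of $\bB_N$;
\item $\Sigma$ imposes at most $CN^{2n-1}d/\eps$ conditions on $|L|$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that a component $R\neq\Delta$ dominates both factors. Put $a'=(b-2)N$ and $\mathcal S'_\ell=\mathcal S_\ell(a',2N)$. Let $(x,y)\in R$ be very general. Then $x\neq y$, and both $x$ and $y$ are very general in $X$.

Let $W_\ell\subset H^0(\ell L)$ be the restriction of $\mathcal S'_\ell$ to $\{x\}\times X$. A linear projection $H^0(\ell L)\to W_\ell$ is injective on the restriction of $\mathcal S'_\ell$ to a general fiber of $p$. It therefore embeds $\mathcal S'_\ell$ in $H^0(\ell a'L)\otimes W_\ell$. By \eqref{codim} and the choice of $b$,
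$$\limsup_{\ell\to\infty}\frac{\codim W_\ell}{\ell^n/n!}\leq(2N)^n\Big(1+\frac{2N+1}{a'}\Big)^n<(2N)^n+N^n.$$
On the blow-up of $X$ at $x$ and $y$, the divisor
$$L-2NE_x-NE_y=\tfrac23(L-3NE_x)+\tfrac13(L-3NE_y)$$
is nef, of volume $d-(2N)^n-N^n$. All members of $W_\ell$ vanish to order at least $2\ell N$ at $x$. So for large $\ell$, some member vanishes to order less than $\ell N$ at $y$. Thus there is $\sigma\in\mathcal S'_\ell$ of multiplicity $\nu<\ell N$ along $R$.

As $R$ dominates the second factor, $X\times\{y\}$ is transverse to $R$ at $(x,y)$. Hence $\sigma(\cdot,y)$ has order exactly $\nu$ at $x$. Choose $z\in H^0(L)$ with $z(x)\neq0$. For $\xi\in H^0(T_X\otimes L)$, the formula
$$\sigma\longmapsto z^{j+1}\xi(\sigma/z^j)=z\,\xi(\sigma)-j\,\sigma\,\xi(z)$$
defines a first-order differential operator $\mathcal O(jL)\to\mathcal O((j+2)L)$. Let it act on the first factor. It lowers the order along $\Delta$ by at most one. If $\sigma(\cdot,y)$ has positive order at $x$, a suitable $\xi$ lowers that order by exactly one. Apply $\nu$ such operators and multiply by $p^*z^{2(\ell N-\nu)}$. The result lies in $\mathcal S_\ell(bN,N)$ and does not vanish at $(x,y)$, a contradiction.

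(2) Put $a=bN$, and suppose that $\Sigma$ imposes $e$ conditions on $|L|$. On the components $R$ in question, choose points $(x_1,y_1),\dots,(x_e,y_e)$ such that $\eps(L;x_i)=\eps$ and the $y_i$ impose independent conditions on $|L|$. By (1) we have $\dim R\geq n>\dim q(R)$. So there are curves $\Gamma_i\ni x_i$ with $\Gamma_i\times\{y_i\}\subset\bB_N$.

The divisor $aL-K_X$ has Seshadri constant at least $a\eps/2$ at $x_i$. By (S1), $\Gamma_i$ imposes at least $a\eps/2-n\geq a\eps/4$ conditions on $|aL|$. The restriction map
$$H^0(aL)\otimes H^0(L)\to\bigoplus_iH^0(X\times\{y_i\},aL)$$
is surjective. Hence $ea\eps/4\leq\codim\mathcal S_1(a,N)\leq CN^{2n}d$ by \eqref{codim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
We require $C_0\geq4n$; the final choice of $C_0$ is made in Step 4. Put $a=bN$, $A=a\,p^*L$ and $M=q^*L$. Pullbacks are denoted by the same letters.

\medskip
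\noindent{\bf Step 1}. An ample divisor on a model of $X\times X$.

By \eqref{codim}, on the blow-up of $\Delta$ the divisor $A+M-NE_\Delta$ has volume at least
$$(A+M)^{2n}-\tbinom{2n}n(2a)^nN^nd>0.$$
Take $\ell$ sufficiently large and divisible that the base ideal $\mathfrak b$ of $\mathcal S_\ell(a,N)$ has zero locus $\bB_N$. Let $\pi\colon Y\to X\times X$ be a projective log resolution of $\mathfrak b$ which is an isomorphism outside $\bB_N$. Write $\mathfrak b\mathcal O_Y=\mathcal O_Y(-\ell G)$. Then $T=A+M-G$ is nef. The volume of a big divisor is the limit of its normalized moving self-intersection numbers (\cite[Theorem 11.4.11]{Laz}). So we may assume that
\begin{equation}\label{loss}
(A+M)^{2n}-T^{2n}<C_1a^nN^nd,\qquad C_1=2^n\tbinom{2n}n+1.
\end{equation}

Write $G=G_\Delta+G'$, where $G_\Delta$ collects the components mapping onto $\Delta$. Let $F$ be the fiber of $p\circ\pi$ over a general point $x$. By Proposition~\ref{base}(1), $x$ is an isolated zero of the ideal $\mathfrak b\mathcal O_{\{x\}\times X}$. So $G_\Delta|_F$ is contracted to $x$ and is disjoint from $G'|_F$. Therefore
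\begin{equation}\label{mu}
\mu:=G_\Delta T^{n-1}F=-G_\Delta^2T^{n-2}F.
\end{equation}
The Hilbert--Samuel multiplicity of this ideal at $x$ is $\ell^n\mu$. As the ideal is contained in $\mathfrak m_x^{\ell N}$, we have $\mu\geq N^n$.

There is an effective $\pi$-exceptional $\bQ$-divisor $E$ with $A+M-E$ ample. Replace $G$ by $(1-\eta)G+\eta E$ for a small rational $\eta>0$. Then $T$ is ample, $G$ is effective and lies over $\bB_N$, both \eqref{loss} and \eqref{mu} still hold, and $\mu\geq N^n/2$.

\medskip
\noindent{\bf Step 2}. Intersection numbers.

Let $B\subset X$ be the intersection of $n-k$ general members of $|L|$, and put $Z=(p\circ\pi)^{-1}(B)$. Then $Z$ is smooth and connected of dimension $n+k$, and it meets each component of $G$ transversally. We shall apply Lemma~\ref{fib} to $Z\to B$, with $v=a^kd$. Put $S=C_1N^nv$.

The left side of \eqref{loss} is the sum of the non-negative numbers $G(A+M)^iT^{2n-1-i}$. Moreover $M$ is nef and $Z\equiv(A/a)^{n-k}$. Hence, on $Z$,
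$$0\leq G\cdot\Theta\leq S$$
for every monomial $\Theta$ of degree $n+k-1$ in $A$, $A+M$ and $T$. Since $G=(A+M)-T$, it follows that $|G^iA^jT^{n+k-i-j}|\leq S$ for $i=1,2$. Since $A^k\equiv vF$ on $Z$, it also follows that
\begin{equation}\label{fiber}
\mu\leq C_1N^n,\qquad T^nF\geq d-nC_1N^n.
\end{equation}

\medskip
\noindent{\bf Step 3}. The K\"unneth class.

Put $h=\dim V$. By the Hodge--Riemann relations, $V$ has a basis $u_1,\dots,u_h$ with $\int_Xu_i\bar u_jL^{n-k}=\kappa\delta_{ij}$, where $|\kappa|=1$. Put
$$\Pi=\sum_ip^*\bar u_i\cdot q^*u_i\in H^{k,k}(B\times X).$$
Its restriction to the diagonal copy of $B$ is $\tau$ times the class of a point, where $|\tau|=h$.

We claim that $\Pi$ vanishes on $R\cap(B\times X)$ for each component $R\neq\Delta$ of $\bB_N$. In case (1) this set has dimension less than $k$. In case (2) the classes $q^*u_i$ vanish on it. In case (3) the classes $p^*\bar u_i$ vanish on it by Lemma~\ref{lef}. The argument of case (1) also applies to the components of $G$ which map to a proper subset of $\Delta$. Thus $\Pi$ restricts to zero on every component of $G'|_Z$. It restricts to $\tau F$ on every component of $G_\Delta|_Z$. So in $H^*(Z)$ we have
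\begin{equation}\label{PG}
\Pi G=\tau FG_\Delta,\qquad\int_Z\Pi\,GT^{n-1}=\tau\mu.
\end{equation}

Next, $\Pi A=0$ by primitivity and Lemma~\ref{lef}, applied to $\bar u_iL$ with $\Sigma=X$. Primitivity also gives $\Pi M^{n-k+1}=0$. Both $M$ and $\bar\Pi$ annihilate $FG_\Delta$, since this cycle is contracted by $\pi$ to a point. Consequently, for any $t$,
\begin{equation}\label{PH}
\Big|\int_Z\Pi\bar\Pi\,(T+tA)^{n-k}\Big|=\Big|\int_{B\times X}\Pi\bar\Pi\,M^{n-k}\Big|=h,
\end{equation}
\begin{equation}\label{PH2}
\Pi\,(T+tA)^{n-k+1}=-\tau FG_\Delta T^{n-k}.
\end{equation}

\medskip
\noindent{\bf Step 4}. The inequality.

Let $t\geq1$, and suppose that $d\geq(n+t)C_1N^n$. By \eqref{fiber}, we have $\mu\leq T^nF$ and $tS\leq A^kT^n$. Use the norm of Lemma~\ref{fib}. Lemma~\ref{HR} and Lemma~\ref{fib}(1) for $G_\Delta$, together with \eqref{mu}, \eqref{PH} and \eqref{PH2}, give
$$\|\Pi\|^2\leq C\Big(h+\frac{h^2\mu}{t^kv}\Big).$$
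By \eqref{PG} and Lemma~\ref{fib}(2), there is $C_2=C_2(n)\geq1$ such that
\begin{align*}
h^2\mu^2\leq\|\Pi\|^2\,\|GT^{n-1}\|^2&\leq C_2\Big(h+\frac{h^2\mu}{t^kv}\Big)t^{k-1}S\\
&\leq C_2t^{k-1}Sh+\frac{2C_1C_2}t\,h^2\mu^2.
\end{align*}
Take $t=4C_1C_2$, and choose $C_0\geq4n$ with $C_0^n\geq(n+t)C_1$. The assumption on $d$ then holds, because $d\geq\eps^n\geq C_0^nN^n$. The last term above equals $h^2\mu^2/2$, so
$$h\leq CS/\mu^2\leq Ca^kd/N^n\leq CN^{k-n}d.\qedhere$$
\end{proof}

\section{Applications of the diagonal criterion to holomorphic forms}\label{s4}

\begin{proof}[Proof of Theorem~\ref{thmH}]
By Lemma~\ref{adm} we may assume that $L$ is admissible. Put $d=L^n$ and $\eps=\eps(L)\geq1$. The case $k=0$ follows from $d\geq\eps^n$, so let $1\leq k<n$.

As $\wedge^kT_X\otimes L$ is globally generated, a general map
$$\iota\colon\Omega^k_X\to\mathcal O(L)^{\oplus\binom nk}$$
is an isomorphism at any prescribed finite set of points. In particular $h^{k,0}(X)\leq Cd$. So we may assume that $\eps$ exceeds any given constant depending on $n$. Put $N=\lfloor\eps^{1/2n}\rfloor$; then $\eps\geq C_0N$.

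Let $\Sigma$ be as in Proposition~\ref{base}, and choose $\iota$ to be an isomorphism at the generic points of $\Sigma$. Let $V\subset H^{k,0}(X)$ consist of the forms $u$ such that $\iota(u)$ vanishes along $\Sigma$. By Proposition~\ref{base}(2), the codimension of $V$ is at most $CN^{2n-1}d/\eps$. Holomorphic forms are primitive.

Let $R\neq\Delta$ be a component of $\bB_N$. If $p(R)=X$, then $q(R)\subset\Sigma$, and condition (2) of Theorem~\ref{criterion} holds by (D). If $p(R)\neq X$, then condition (3) holds by (D), because $uL^{n-k}$ has type $(n,n-k)$. Therefore
$$h^{k,0}(X)\leq C\Big(N^{k-n}+\frac{N^{2n-1}}\eps\Big)d\leq C\eps^{-\frac1{2n}}d.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmK}]
We have $L_i^n=g_iL^n$, and $\eps(L_i)\to\infty$ by Lemma~\ref{grow}. Theorem~\ref{thmH} gives $h^{k,0}(X_i)/g_i\to0$ for $k<n$. Since $\chi$ is multiplicative in \'etale covers,
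$$\chi(X,K_X)=\lim_{i\to\infty}\frac{h^{n,0}(X_i)}{g_i}\geq0.\qedhere$$
\end{proof}

\section{Betti numbers of varieties with large fundamental groups}\label{s5}

For classes of other Hodge types, condition (3) of Theorem~\ref{criterion} is no longer automatic. We first bound the cohomology modulo a fixed closed subset, and then use induction on dimension. For a closed subset $W\subset X$, write $W_i$ for its preimage in $X_i$.

\begin{prop}\label{generic}
Let $X$ be a smooth projective variety of dimension $n\geq1$, with a tower which is large at some point. Let $j>n$ and $\delta>0$. Then there is a proper closed subset $W\subset X$ such that, for all large $i$,
$$\dim\ker\big(H^j(X_i)\to H^j(W_i)\big)\leq\delta g_i.$$
\end{prop}
\begin{proof}
This is clear for $j\geq2n$, so put $k=2n-j$ and assume that $1\leq k<n$. Fix $N$. Let $\bB^{(i)}$ and $\Sigma^{(i)}$ be the sets $\bB_N$ and $\Sigma$ attached to $(X_i,L_i)$.

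The set $\Sigma^{(i)}$ is invariant under the deck group. If it is nonempty, it therefore imposes at least $g_i$ conditions on $|L_i|$ (see Subsection~\ref{towers}). By Lemma~\ref{grow} and Proposition~\ref{base}(2), there is $i_0$ such that $\eps(L_i)\geq C_0N$ and $\Sigma^{(i)}=\emptyset$ for all $i\geq i_0$. For such $i$, no component of $\bB^{(i)}$ other than $\Delta$ dominates the first factor.

Let $W\subsetneq X$ be the union of a smooth member of $|L|$ and the images in $X$ of the sets $p(R)$, for the components $R\neq\Delta$ of $\bB^{(i_0)}$. Pulling back sections shows that, for $i\geq i_0$,
$$\bB^{(i)}\subset(X_i\times_{X_{i_0}}X_i)\cup(W_i\times X_i).$$
The first set on the right is finite over $X_i$. So each component $R\neq\Delta$ of $\bB^{(i)}$ has either $\dim R<n$ or $p(R)\subset W_i$.

By the hard Lefschetz theorem, the kernel in question is isomorphic to
$$U=\{u\in H^k(X_i)\mid(uL_i^{n-k})|_{W_i}=0\}.$$
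This is a Hodge substructure by (D). Its members are primitive, because $W_i$ contains a smooth member of $|L_i|$. Theorem~\ref{criterion} applies to each Hodge component of $U$, through conditions (1) and (3). It gives $\dim U\leq CN^{k-n}L^ng_i$, which is at most $\delta g_i$ if $N$ was chosen large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Poincar\'e duality we may assume that $j>n$. For a closed subset $\Sigma\subset X$, put
$$r(\Sigma)=\limsup_{i\to\infty}\frac1{g_i}\operatorname{rank}\big(H^j(X_i)\to H^j(\Sigma_i)\big).$$
We show that $r(\Sigma)=0$ by induction on $\dim\Sigma$. The case of dimension $0$ is trivial. By (D), $r(\Sigma)$ is at most the sum of its values on the irreducible components, so we may assume that $\Sigma$ is irreducible.

Let $Z\to\Sigma$ be a resolution. Each $Z\times_XX_i$ is a disjoint union of copies of one connected cover of $Z$, and these covers form a tower over $Z$. Every curve through a general point of $Z$ maps birationally onto a curve of $X$, so this tower is large at such a point.

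Fix $\delta>0$. Since $j>\dim Z$, Proposition~\ref{generic} gives a proper closed subset $W\subset Z$ such that the kernel of
$$H^j(Z\times_XX_i)\to H^j(W\times_XX_i)$$
has dimension at most $\delta g_i$ for large $i$. The restriction from $X_i$ to $W\times_XX_i$ factors through $\Sigma'_i$, where $\Sigma'\subsetneq\Sigma$ is the image of $W$. By (D) and induction,
$$r(\Sigma)\leq\delta+r(\Sigma')=\delta.$$
Hence $r(\Sigma)=0$. Taking $\Sigma=X$ gives $b_j(X_i)/g_i\to0$.

Euler characteristics are multiplicative in \'etale covers, so
$$(-1)^n\chi_{\rm top}(X)=\lim_i\frac{b_n(X_i)}{g_i},\qquad(-1)^{n-r}\chi(X,\Omega^r_X)=\lim_i\frac{h^{r,n-r}(X_i)}{g_i}.$$
Both limits are non-negative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corS}]
A compact curve in a K\"ahler manifold has nonzero homology class, so the contractible universal cover of $X$ contains none. Thus $\pi_1(X)$ is large. By residual finiteness the algebraic fundamental group is large as well, and a cofinal tower satisfies $\bigcap\Gamma_i=\{1\}$. For such a tower, L\"uck's approximation theorem \cite{Luck94} identifies $\lim b_j(X_i)/g_i$ with the $j$-th $L^2$-Betti number. Now apply Theorem~\ref{thmB}.
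\end{proof}

\section{Examples}\label{s6}

\begin{exmp}
Let $X$ be a product of $n$ curves of genus $g\geq2$, and let $L=K_X$. Then $\eps(L)=2g-2$, $L^n=n!\,(2g-2)^n$ and $h^{k,0}(X)=\binom nkg^k$. So $h^{k,0}(X)/L^n$ has order $\eps(L)^{k-n}$. Hence Theorem~\ref{thmH} fails for $k=n$, and for $k<n$ the exponent $\frac1{2n}$ cannot be replaced by any number larger than $n-k$.
\end{exmp}

\begin{exmp}
Let $X$ be the blow-up of an abelian $3$-fold at a point. Its algebraic fundamental group is generically large, and $\chi(X,K_X)=0$, so the inequality in Theorem~\ref{thmK} is sharp. On the other hand $\chi_{\rm top}(X)=2$ and $b_2(X_i)/g_i\to1$. So ``large'' cannot be weakened to ``generically large'' in Theorem~\ref{thmB}.
\end{exmp}

\end{document}
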